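\documentclass[12pt, leqno]{amsart}

\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{intthm}{Theorem}
\renewcommand{\theintthm}{\Alph{intthm}}

\theoremstyle{definition}
\newtheorem{defi}[lemma]{Definition}

\newcommand{\mbF}{\mathbb{F}}
\newcommand{\mbZ}{\mathbb{Z}}
\newcommand{\mcF}{\mathcal{F}}
\newcommand{\mcL}{\mathcal{L}}
\newcommand{\mcO}{\mathcal{O}}
\newcommand{\mr}{\mathrm}
\newcommand{\Zone}{\widehat{\mbZ}{}'(1)}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title[Open homomorphisms between tame fundamental groups]{Open homomorphisms between tame fundamental groups of affine curves over $\overline{\mbF}_p$}
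\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper concerns the anabelian geometry of curves over algebraically closed fields of characteristic $p>0$. We prove that every open homomorphism between the tame fundamental groups of two affine hyperbolic curves of the same type over $\overline{\mbF}_p$ is induced by a unique isomorphism of schemes. No condition is imposed on the genus, on $p$, or on the $p$-ranks of the curves. This establishes the weak Hom-version conjecture of Hu, Yang, and Zong at every closed point of $M_{g,n}$ with $n\geq 1$. It follows that each such curve is singled out, among all curves of its type in characteristic $p$, by a finite list of finite groups that do not occur as Galois groups of its tame coverings.
\end{abstract}

\maketitle

\footnotetext{2020 {\it Mathematical Subject Classification}: Primary 14H30, Secondary 14G17, 14G32;}
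\footnotetext{Key words: positive characteristic, tame fundamental group, anabelian geometry, Hasse-Witt invariant}

\tableofcontents

\section{Introduction}

\subsection{Hom-version problem for tame fundamental groups}

Let $p$ be a prime and $(g,n)$ a pair of nonnegative integers with $2g-2+n>0$. Denote by $M_{g,n}$ the coarse moduli space over $\mbF_p$ of smooth projective curves of genus $g$ with $n$ unordered marked points. A point $q\in M_{g,n}$ determines a marked curve over an algebraic closure of its residue field. Removing the marked points gives a hyperbolic curve {\bf of type $(g,n)$}, whose tame fundamental group will be denoted by $\pi_1^{\mr{t}}(q)$.

In characteristic zero, the corresponding group depends only on $(g,n)$. In characteristic $p$ it varies with the curve, a phenomenon investigated in, e.g., \cite{PoSa}, \cite{Ray2}, \cite{Tam3}, and \cite{Tam4}. See also \cite{Sar} and \cite{Tam1} for the full \'etale fundamental groups of affine curves. The {\bf weak Isom-version conjecture} of A.~Tamagawa (cf.~\cite[Conjecture 2.2]{Tam2}) predicts that $\pi_1^{\mr{t}}(q)$ determines $q$.

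If $q_2$ lies in the closure of $q_1$, then there is a surjective specialization homomorphism $\pi_1^{\mr{t}}(q_1)\twoheadrightarrow \pi_1^{\mr{t}}(q_2)$ (cf.~\cite[Expos\'e XIII]{SGA1}). The {\bf weak Hom-version conjecture} (cf.~\cite[Section 2.1]{HYZ}) asserts the converse:
\begin{equation}\label{EqConj}
\mr{Hom}^{\mr{open}}\big(\pi_1^{\mr{t}}(q_1),\pi_1^{\mr{t}}(q_2)\big)\neq\emptyset \ \Longleftrightarrow \ q_2\in\overline{\{q_1\}}.
\end{equation}
It implies Tamagawa's conjecture, and it is the smooth case of the homeomorphism conjecture of Y.~Yang (cf.~\cite{Yan}).

Previous work has concentrated on the case where $q_1$ is a closed point. For $g=0$ and $q_1$ closed, the Isom-version was proved in \cite{Tam3} and the Hom-version in \cite{HYZ}.\footnote{Theorem 1.2 in the arXiv version of \cite{HYZ} is printed without the restriction $g=0$. The abstract of that paper, its main theorem, and the method described there concern genus $0$.} Yang extended the latter to stable curves of genus $0$ and also treated the type $(1,1)$ (cf.~the introduction of \cite{Yan}). For arbitrary genus, it is known from \cite{Tam4} that only finitely many closed points have a given tame fundamental group. The genus $0$ arguments detect linear relations among the coordinates of the marked points through the vanishing of generalized Hasse-Witt invariants. In higher genus, holomorphic differentials contribute to these invariants, and a character is no longer determined by its ramification.

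\subsection{Geometricity of open homomorphisms}

Our first main result describes all open homomorphisms between affine curves of a given type over $\overline{\mbF}_p$.

\begin{intthm}[cf.~Theorem \ref{ThMain}]\label{ThA}
Let $U_1$ and $U_2$ be hyperbolic curves over $\overline{\mbF}_p$ of the same type $(g,n)$ with $n\geq 1$. Then, the natural map
\[
\mr{Isom}(U_1,U_2)\longrightarrow \mr{Hom}^{\mr{open}}\big(\pi_1^{\mr{t}}(U_1),\pi_1^{\mr{t}}(U_2)\big)/\mr{Inn}\big(\pi_1^{\mr{t}}(U_2)\big)
\]
is bijective, where the left-hand side denotes the set of isomorphisms of schemes.
\end{intthm}

Let us describe the proof. A surjection of fundamental groups gives only an inequality between generalized Hasse-Witt invariants. To extract information from it, we must produce characters whose invariants drop on $U_1$ but are maximal on $U_2$.

For the first requirement, we attach to each unit an operator on a finite-dimensional space of twisted differentials. Products of these operators compute Hasse-Witt invariants of Kummer twists. Their matrices have entries in a finite field, so suitable powers are projectors. These projectors fix the holomorphic differentials and allow us to compute with residues alone. In this way, an additive relation among units forces a certain product of operators to be singular (cf.~Proposition \ref{PropWord}).

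For the second requirement, note that a homomorphism of fundamental groups is not known in advance to preserve Kummer characters. The discrepancy is a torsion point of the Jacobian, and its whole orbit under multiplication by $p$ has to avoid certain theta divisors. We achieve this by appending many free base-$p$ digits to the character (cf.~Lemma \ref{LemOrbit} and Proposition \ref{PropTransfer}). It follows that additive relations among units pass from the coverings of $U_1$ to those of $U_2$, and this yields an isomorphism of function fields.

The use of Hasse-Witt invariants to detect $\mbF_p$-linear relations is due to Tamagawa \cite{Tam3}. Apart from standard facts, our proof relies on two results: his generalization of M.~Raynaud's theorem on theta divisors (cf.~Theorem \ref{ThTheta}), and the preservation of inertia subgroups together with their field structures (cf.~Theorem \ref{ThInertia}).

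\subsection{Characterization of curves via finite Galois groups}

Denote by $\pi_A^{\mr{t}}(q)$ the set of isomorphism classes of finite quotients of $\pi_1^{\mr{t}}(q)$. Combining Theorem \ref{ThA} with specialization, we obtain our second main result.

\begin{intthm}[cf.~Corollary \ref{CorHom}]\label{ThB}
Suppose that $n\geq 1$. Let $q_1$ be a closed point of $M_{g,n}$ and $q_2$ an arbitrary point of $M_{g,n}$. Then, the following conditions are equivalent:
\begin{itemize}
\item[(a)] There exists an open homomorphism $\pi_1^{\mr{t}}(q_1)\rightarrow\pi_1^{\mr{t}}(q_2)$;
\item[(b)] $\pi_A^{\mr{t}}(q_2)\subseteq \pi_A^{\mr{t}}(q_1)$;
\item[(c)] $q_1=q_2$.
\end{itemize}
In particular, \eqref{EqConj} holds in every genus when $n\geq 1$ and $q_1$ is closed.
\end{intthm}

The Hom-version also gives a criterion involving only finitely many groups.

\begin{intthm}[cf.~Corollary \ref{CorFinite}]\label{ThC}
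Suppose that $n\geq 1$, and let $q$ be a closed point of $M_{g,n}$. Then, there exists a finite set $\mathcal{G}$ of finite groups such that $q$ is the only point $q'\in M_{g,n}$ satisfying $\mathcal{G}\cap\pi_A^{\mr{t}}(q')=\emptyset$.
\end{intthm}

Our argument needs cusps, and it uses that the source curve is defined over $\overline{\mbF}_p$. We make no claim about \eqref{EqConj} when $n=0$ or when $q_1$ is not closed.

\subsection{Notation and Conventions}

We set $k:=\overline{\mbF}_p$. Curves are smooth and connected, and homomorphisms of profinite groups are continuous.

For an affine curve $U$ over $k$, we write $X$ for its compactification, $g$ for the genus, $S:=X\setminus U$ for the set of {\bf cusps}, $K$ for the function field, and $J$ for the Jacobian. Except in Section \ref{SSOrbit}, the group $J$ is written multiplicatively. Subsets of $S$ are identified with reduced divisors. A {\bf unit} is an element of $\mcO(U)^\times$. Since $J(k)$ is a torsion group, the divisors of units form a subgroup of finite index in the group $\mr{Div}^0(S)$ of degree $0$ divisors supported on $S$.

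Let $\widetilde{K}$ be the maximal Galois extension of $K$ that is unramified over $U$ and tamely ramified over $S$. We set $\Pi:=\mr{Gal}(\widetilde{K}/K)=\pi_1^{\mr{t}}(U)$ and denote by $\widetilde{S}$ the set of places of $\widetilde{K}$ above $S$. The inertia subgroup of each element of $\widetilde{S}$ is canonically isomorphic to $\Zone:=\varprojlim_{p\nmid M}\mu_M(k)$.

A {\bf character} is a homomorphism $\Pi\rightarrow k^\times$ with open kernel. It is {\bf unramified} if it is trivial on all inertia subgroups. We identify an unramified character with the line bundle of functions transforming by it. Thus, unramified characters are the elements of $J(k)$ of order prime to $p$. For a unit $f$ and a positive integer $M$ prime to $p$, we denote by $\kappa_M(f)$ the character $\sigma\mapsto\sigma(f^{1/M})/f^{1/M}$.

The {\bf stable part} of a semilinear endomorphism $\Phi$ of a $k$-vector space is the sum of all finite-dimensional subspaces $W$ with $\Phi(W)=W$.

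\vspace{6mm}
\section{Generalized Hasse-Witt invariants}

In this section, we recall the theta divisors of Raynaud and Tamagawa, and we express the Hasse-Witt invariants of Kummer twists in terms of the Cartier operator. Here and in Section \ref{SWords}, $U$ denotes an affine curve over $k$ with $g\geq 2$ and $\sharp(S)\geq 4$.

\subsection{Twisted Cartier operators}

For $\theta\in J(k)$ and a divisor $D$ of positive degree, we set
\[
H(\theta,D):=H^0(X,\Omega_X\otimes\theta(D)).
\]
This space has dimension $g-1+\deg(D)$. Let $C$ denote the Cartier operator. It is $p^{-1}$-linear, and $C^m$ sends a differential with a pole of order at most $\mu\in\mbZ$ at a given point to one with a pole of order at most $\lceil\mu/p^m\rceil$ there. Hence, for $f\in K^\times$ and divisors $D$, $D'$ of positive degree with $p^mD'-D+\dv(f)\geq 0$, we obtain a map
\begin{equation}\label{EqCartier}
C^m_f : H(\theta^{p^m},D)\longrightarrow H(\theta,D'),\qquad \omega\mapsto C^m(f\omega).
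\end{equation}
Up to Frobenius twist, these maps are the fibers of a morphism of vector bundles on $J$, constructed from the relative Cartier operator and a Poincar\'e bundle. In particular, bijectivity of \eqref{EqCartier} is an open condition on $\theta$. Note also that
\begin{equation}\label{EqCompose}
C^{m'}_{f'}\circ C^m_f=C^{m+m'}_{f\cdot (f')^{p^m}}.
\end{equation}

\begin{thm}[cf.~{\cite[Theorem 2.5]{Tam3}}, generalizing \cite{Ray1}]\label{ThTheta}
Let $E$ be an effective divisor of degree $p^m-1$ on $X$. Then, for a general line bundle $\mcL$ of degree $-1$, the map $H^1(X,\mcL)\rightarrow H^1(X,\mcL^{\otimes p^m}(E))$ induced by the $m$-th iterate of Frobenius is bijective.
\end{thm}

Taking $E=p^mD'-D+\dv(f)$ and $\mcL=\theta^{-1}(-D')$, we see from Serre duality that {\it if $\deg(D)=\deg(D')=1$, then \eqref{EqCartier} is bijective for all $\theta$ in a dense open subset of $J$.} We will use the theorem in this form.

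\begin{lemma}\label{LemNeutral}
Let $\emptyset\neq B\subseteq B'\subseteq S$, and let $f$ be a unit such that $(p^m-1)B+\dv(f)\geq 0$ and $\ord_s(f)=0$ for $s\in B'\setminus B$. Then, \eqref{EqCartier} is bijective for $D=D'=B'$ if and only if it is bijective for $D=D'=B$.
\end{lemma}

\begin{proof}
Taking polar parts identifies $H(\theta,B')/H(\theta,B)$ with $\bigoplus_{s\in B'\setminus B}\theta|_s$. The map induced by $C^m_f$ on these quotients is diagonal, and it is nonzero on each summand because $f(s)\neq 0$.
\end{proof}

The point of the next lemma is that the open set does not depend on $m$ or $a$.

\begin{lemma}\label{LemBlock}
Let $u$ be a unit with $\dv(u)=e(c-b)$, where $b$, $c$ are distinct cusps and $e>0$. Then, there exists a dense open subset $J_u\subseteq J$ such that
\[
C^m_{u^a}:H(\theta^{p^m},b)\longrightarrow H(\theta,b)
\]
is bijective whenever $0\leq ea<p^m$ and $\theta^{p^i}\in J_u$ for all $i\geq 0$.
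\end{lemma}

\begin{proof}
Write $a=\sum_{i<m}a_ip^i$ with $0\leq a_i<p$, and set
\[
d_i:=\Big\lfloor e\,p^{-i}\sum_{j<i}a_jp^j\Big\rfloor,\qquad D_i:=b+d_i(b-c)\qquad (0\leq i\leq m).
\]
Then, $0\leq d_i<e$ and $D_0=D_m=b$. The integer $\rho_i:=d_i+ea_i-pd_{i+1}$ lies between $0$ and $p-1$, and
\[
pD_{i+1}-D_i+a_i\dv(u)=(p-1-\rho_i)b+\rho_ic\geq 0.
\]
By \eqref{EqCompose}, the map in question is the composite of the maps
\[
C^1_{u^{a_i}}:H(\theta^{p^{m-i}},D_i)\longrightarrow H(\theta^{p^{m-i-1}},D_{i+1}).
\]
Each $D_i$ has degree $1$, and there are only finitely many possible triples $(d_i,a_i,d_{i+1})$. We take $J_u$ to be the intersection of the open sets provided by Theorem \ref{ThTheta} for these triples.
\end{proof}

\subsection{Kummer twists of characters}

Let $\chi$ be a character and $V\rightarrow U$ the cyclic covering corresponding to $\mr{Ker}(\chi)$. Denote by $\Omega_\chi$ the $\chi$-eigenspace of $H^0(V,\Omega_V)$. If $\chi^{p^\nu}=\chi$ with $\nu>0$, then $C^\nu$ acts on $\Omega_\chi$, and we define
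\[
\gamma(\chi)
\]
to be the dimension of its stable part. This is a logarithmic variant of the {\bf generalized Hasse-Witt invariant} (cf.~\cite{Nak}, \cite{Tam3}).

Let $\overline{V}$ be the compactification of $V$ and $S_V$ its set of cusps. Taking residues shows that the stable part of $C$ on $H^0(V,\Omega_V)$ is an extension of $\mr{Div}^0(S_V)\otimes k$ by the stable part of $C$ on $H^0(\overline{V},\Omega_{\overline{V}})$. By Serre duality and Artin-Schreier theory, the latter is dual to $\mr{Hom}(\mr{Ker}(\chi),\mbF_p)\otimes k$. Writing $[-]$ for eigenspaces, we obtain
\begin{equation}\label{EqGamma}
\gamma(\chi)=\dim\big(\mr{Hom}(\mr{Ker}(\chi),\mbF_p)\otimes k\big)[\chi^{-1}]+\dim\big(\mr{Div}^0(S_V)\otimes k\big)[\chi].
\end{equation}

\begin{lemma}\label{LemKummer}
Let $P=p^\nu$ with $\nu>0$, and let $\theta$ be an unramified character with $\theta^P=\theta$. Let $B$ be a nonempty subset of $S$ and $f$ a unit such that $\ord_s(f)>0$ for $s\in S\setminus B$ and $\ord_s(f)>1-P$ for $s\in B$. Then,
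\[
\gamma\big(\theta\cdot\kappa_{P-1}(f)^{-1}\big)\leq g-1+\sharp(B),
\]
and equality holds if and only if $C^\nu_f$ is bijective on $H(\theta,B)$.
\end{lemma}

\begin{proof}
Choose $z\in\widetilde{K}$ with $z^{P-1}=f$. The eigenspace of $\theta\cdot\kappa_{P-1}(f)^{-1}$ is $z^{-1}\Omega_\theta$, and $C^\nu(z^{-1}\omega)=z^{-1}C^\nu(f\omega)$. Thus, the left-hand side is the dimension of the stable part of $C^\nu_f$ on $\Omega_\theta$. This operator preserves $H(\theta,B)$, so it suffices to show that the stable part is contained in $H(\theta,B)$.

Let $W\neq 0$ be finite-dimensional with $C^\nu_f(W)=W$, and let $\mu$ be the largest pole order at $s\in S$ of an element of $W$. Then, $\mu\leq\lceil(\mu-\ord_s(f))/P\rceil$, that is,
\[
(P-1)(\mu-1)\leq-\ord_s(f).
\]
Hence, $\mu\leq 0$ for $s\notin B$ and $\mu\leq 1$ for $s\in B$.
\end{proof}

\vspace{6mm}
\section{Words of units}\label{SWords}

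This section attaches operators to finite sequences of units. We then construct a sequence whose degeneracy is equivalent to the vanishing of a prescribed residue (cf.~Proposition \ref{PropWord}).

\subsection{Operators associated to units}

We say that a property holds for a {\bf general} $\eta$ if there is a dense open subset $J'\subseteq J$ such that it holds for every unramified character $\eta$ with $\eta^{p^i}\in J'$ for all $i\geq 0$. Such characters always exist (cf.~Lemma \ref{LemGeneral}). We call an unramified character $\eta\neq 1$ {\bf ordinary} if $C:H(\theta^p,S)\rightarrow H(\theta,S)$ is bijective for every $\theta$ of the form $\eta^{p^i}$. By Theorem \ref{ThTheta} and Lemma \ref{LemNeutral}, a general $\eta$ is ordinary.

Let $\eta$ be ordinary. For a nonempty subset $B\subseteq S$, we write $Y_B:=H(\eta,B)$, and we abbreviate $Y_{\{b,c\}}$ to $Y_{bc}$, etc. Every element of $\Omega_\eta$ is sent by a power of $C$ to a differential with at most simple poles. It follows that
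\[
\Omega_\eta=Y_S\oplus\Omega_\eta^{\mr{nil}},
\]
where $\Omega^{\mr{nil}}_\eta$ consists of the differentials killed by a power of $C$. For a unit $f$, we denote by
\[
T_f:Y_S\longrightarrow Y_S
\]
the $k$-linear map given by multiplication by $f$ followed by the projection to $Y_S$. If $p^m$ exceeds all pole orders of $f$, then
\begin{equation}\label{EqT}
C^m\circ T_f=C^m_f\quad\text{on }Y_S.
\end{equation}
Indeed, the difference of the two sides takes values in differentials that have at most simple poles and are killed by a power of $C$.

For each $s\in S$, fix a point above $s$ on the \'etale covering of $X$ defined by $\eta$, and denote by $\Res_s$ the residue at this point. It vanishes on $\Omega_\eta^{\mr{nil}}$, because $\Res_s(C\omega)^p=\Res_s(\omega)$. Hence, for $\omega\in Y_S$,
\begin{equation}\label{EqRes}
\Res_s(T_f\omega)=\Res_s(f\omega),
\end{equation}
and this equals $f(s)\Res_s(\omega)$ if $f$ is regular at $s$.

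\begin{lemma}\label{LemRegular}
Let $f$ be a unit that is regular away from a cusp $c$, and let $b$ be either $c$ or a zero of $f$. Then, for a general $\eta$, the operator $T_f$ induces a bijection $Y_b\xrightarrow{\sim}Y_c$.
\end{lemma}

\begin{proof}
We have $T_f(Y_b)\subseteq Y_c$ by \eqref{EqRes}. Fix $m$ such that $p^m$ exceeds the pole order of $f$. Then, $p^mc-b+\dv(f)\geq 0$, so the assertion follows from \eqref{EqT} and Theorem \ref{ThTheta}.
\end{proof}

\begin{defi}\label{DefWord}
A {\bf word} is a finite sequence $w=(f_1,\dots,f_l)$ of units, not all constant. We set $T_w:=T_{f_l}\circ\cdots\circ T_{f_1}$. We denote by $B(w)$ the set of cusps $s$ such that the sequence $(\ord_s(f_i))_i$ either is zero or has negative last nonzero term. Then, $\emptyset\neq B(w)\neq S$, and $T_w(Y_S)\subseteq Y_{B(w)}$ by \eqref{EqRes}. We say that $w$ is {\bf nondegenerate at $\eta$} if $T_w$ is bijective on $Y_{B(w)}$.
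\end{defi}

Nondegeneracy at $\eta$ depends only on the divisors of the $f_i$.

\begin{lemma}\label{LemWindow}
Let $\eta$ be ordinary and $w=(f_1,\dots,f_l)$ a word. For $N>0$, set
\[
Q:=p^N,\qquad L:=lN,\qquad F:=\prod_{i=1}^l f_i^{Q^{i-1}}.
\]
If $N$ is sufficiently divisible, then $\eta^Q=\eta$ and the following assertions hold:
\begin{itemize}
\item[(i)] $\ord_s(F)>0$ for $s\in S\setminus B(w)$, and $1-p^L<\ord_s(F)\leq 0$ for $s\in B(w)$;
\item[(ii)] $w$ is nondegenerate at $\eta$ if and only if $C^L_F$ is bijective on $Y_{B(w)}$.
\end{itemize}
\end{lemma}

\begin{proof}
Assertion (i) holds as soon as $Q>1+\max_{i,s}|\ord_s(f_i)|$.

Choose $N_0>0$ with $\eta^{p^{N_0}}=\eta$. The semilinear bijection $C^{N_0}$ of $Y_S$ admits a basis of fixed vectors. If $N$ is a sufficiently divisible multiple of $N_0$, then the matrices of the $T_{f_i}$ in this basis have entries in $\mbF_Q$, so the $T_{f_i}$ commute with $C^N$. By \eqref{EqCompose} and \eqref{EqT}, we have
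\[
C^L_F=(C^N\circ T_{f_l})\circ\cdots\circ(C^N\circ T_{f_1})=C^L\circ T_w
\]
on $Y_S$. Since $C^L$ is bijective on $Y_{B(w)}$, this proves (ii).
\end{proof}

\subsection{A word detecting a residue}\label{SSWord}

Fix four distinct cusps $b,c,d,x$, and set $B_0:=\{b,c,d,x\}$. Also, fix an integer $e>0$ and, for all distinct $s,s'\in B_0$, a unit $u_{ss'}$ with divisor $e(s-s')$.

Let $\eta$ be general. By \eqref{EqRes}, the operator $T_{u_{ss'}}$ maps $Y_{B_0}$ into $Y_{B_0\setminus\{s\}}$ and $Y_{ss'}$ into $Y_{s'}$. By Lemma \ref{LemRegular}, it is injective on $Y_s$ and bijective on $Y_{s'}$. By \eqref{EqRes} again, it is bijective on $Y_{B_0\setminus\{s\}}$. Hence, its kernel in $Y_{B_0}$ is spanned by a unique element
\begin{equation}\label{EqKernel}
\omega_{ss'}\in Y_{ss'}\quad\text{with}\quad \Res_s(\omega_{ss'})=1,\quad \Res_{s'}(\omega_{ss'})\neq 0.
\end{equation}
Every invertible matrix over $k$ has finite order. Thus, for sufficiently divisible $t>0$, the operator $\varepsilon_{ss'}:=T_{u_{ss'}}^t$ is given on $Y_{B_0}$ by
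\begin{equation}\label{EqProjector}
\varepsilon_{ss'}(\omega)=\omega-\Res_s(\omega)\cdot\omega_{ss'}.
\end{equation}

We call a unit $f$ {\bf adapted} if it is regular away from $x$ and satisfies $f(b)=f(c)=1$ and $f(d)\neq 0$. For such an $f$, we set
\[
M_f:=\varepsilon_{cb}\circ T_f\circ\varepsilon_{bc}\circ T_f^{t-1}.
\]
This applies in particular to $f=1$. Given adapted units $f_1,\dots,f_r$ with $r\geq 1$, we define $w_t(f_1,\dots,f_r)$ to be the word obtained by reading off, from right to left, the units in the product
\begin{equation}\label{EqWord}
\varepsilon_{xb}\circ\varepsilon_{bd}\circ(M_1^{t-1}\circ M_{f_r})\circ\cdots\circ(M_1^{t-1}\circ M_{f_1}).
\end{equation}
For a given $t$, this word does not involve $\eta$.

\begin{prop}\label{PropWord}
Let $f_1,\dots,f_r$ be adapted units, and set $h:=f_1+\cdots+f_r$. Let $\eta$ be general, and let $t$ be sufficiently divisible (depending on $\eta$). Then, $w_t(f_1,\dots,f_r)$ is nondegenerate at $\eta$ if and only if $\Res_x(h\,\omega_{bc})\neq 0$.
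\end{prop}

\begin{proof}
Write $w$ for this word. Inspecting its last letters gives $B(w)\cap B_0=\{b,d\}$. All letters are regular outside $B_0$, so they all have order $0$ at each point of $B(w)\setminus B_0$. By \eqref{EqRes}, $T_w$ preserves $Y_{bd}$, and $w$ is nondegenerate if and only if $T_w$ is bijective on $Y_{bd}$.

Set $\lambda:=\Res_c(\omega_{bc})$ and $\mu:=\Res_b(\omega_{cb})$, both of which are nonzero. Let $f$ be one of $1,f_1,\dots,f_r$. By Lemma \ref{LemRegular} and \eqref{EqRes}, $T_f$ is bijective on $Y_{B_0}$ and preserves $\Res_b$ and $\Res_c$. We may assume that $T_f^t=\mr{id}$ on $Y_{B_0}$ and that $(\lambda\mu)^t=1$. Then, \eqref{EqProjector} gives
\[
M_f(\omega)=\omega+\Res_b(\omega)\cdot(\lambda\,\omega_{cb}-T_f\omega_{bc})\qquad(\omega\in Y_{bdx}).
\]
The differential $\lambda\,\omega_{cb}-T_f\omega_{bc}$ has residue $0$ at $c$ and $d$, residue $\lambda\mu-1$ at $b$, and residue $-a_f$ at $x$, where $a_f:=\Res_x(f\omega_{bc})$. Therefore, $M_f$ preserves $Y_{bdx}$, is the identity on $Y_d$, and transforms the residues at $x$ and $b$ by
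\[
(\Res_x,\Res_b)\longmapsto(\Res_x-a_f\Res_b,\ \lambda\mu\Res_b).
\]
Since $a_1=0$, the product of the operators $M_1^{t-1}\circ M_{f_j}$ transforms them by
\[
(\Res_x,\Res_b)\longmapsto(\Res_x-\beta\Res_b,\ \Res_b),\qquad \beta:=\sum_j a_{f_j}=\Res_x(h\,\omega_{bc}).
\]

Now, take $\omega\in Y_{bd}$ with $\Res_b(\omega)=1$. After applying this product, the pair of residues is $(-\beta,1)$. After applying $\varepsilon_{bd}$, it is $(-\beta,0)$. After applying $\varepsilon_{xb}$, it is $(0,\beta\Res_b(\omega_{xb}))$. Thus, $T_w$ is the identity on $Y_d$ and acts on the line $Y_{bd}/Y_d$ by the scalar $\beta\Res_b(\omega_{xb})$. The assertion follows from \eqref{EqKernel}.
\end{proof}

\vspace{6mm}
\section{Comparison along an open homomorphism}

In this section, we prove that nondegeneracy of words passes from the target of an open homomorphism to its source (cf.~Proposition \ref{PropTransfer}). Let $U_1$, $U_2$ be affine hyperbolic curves over $k$ of the same type $(g,n)$, and let
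\[
\alpha:\Pi_1\longrightarrow\Pi_2
\]
be an open homomorphism. Objects associated to $U_i$ carry the subscript $i$.

\subsection{Inertia subgroups and characters}\label{SSInertia}

The maximal abelian prime-to-$p$ quotient of an open subgroup of index $d$ in $\Pi_i$ is free of rank $d(2g-2+n)+1$. It follows that $\alpha$ is surjective, and that $\chi\mapsto\chi\circ\alpha$ is a bijection between the characters of $\Pi_2$ and those of $\Pi_1$.

The following result was proved for isomorphisms in \cite[Section 5]{Tam3}.

\begin{thm}[cf.~{\cite[Section 3]{HYZ}}, {\cite[Theorem 0.4]{Yan}}]\label{ThInertia}
The image under $\alpha$ of an inertia subgroup of $\Pi_1$ is an inertia subgroup of $\Pi_2$, and every inertia subgroup of $\Pi_2$ arises in this way. Moreover, for each $\widetilde{s}\in\widetilde{S}_1$, the resulting automorphism of $\Zone$ is induced by an automorphism of the field $k$.
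\end{thm}

Distinct elements of $\widetilde{S}_i$ have distinct inertia subgroups (cf.~\cite[Lemma 5.1]{Tam3}). Hence, $\alpha$ induces an equivariant surjection $\widetilde{S}_1\rightarrow\widetilde{S}_2$ and a bijection $S_1\xrightarrow{\sim}S_2$, by which we identify both sets with a single set $S$.

The automorphism of $\Zone$ in the theorem depends only on the image of $\widetilde{s}$ in $S$. The kernel of the natural map $\bigoplus_{s\in S}\Zone\rightarrow\Pi_i^{\mr{ab}}$ is the diagonal, so this automorphism does not depend on $\widetilde{s}$ at all. We use it to identify the constant fields of $U_1$ and $U_2$. Thus, we may assume that $\alpha$ induces the identity of $\Zone$ on every inertia subgroup.

An open subgroup $H\subseteq\Pi_2$ and its preimage $\alpha^{-1}(H)$ define coverings $V_2\rightarrow U_2$ and $V_1\rightarrow U_1$, which we call {\bf corresponding coverings}. Their cusps are in bijection, compatibly with ramification indices. Hence, $V_1$ and $V_2$ have the same type, and everything said above applies to $\alpha^{-1}(H)\twoheadrightarrow H$. For all sufficiently small $H$, these curves have genus at least $2$ and at least $4$ cusps.

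Applying \eqref{EqGamma} to corresponding cyclic coverings, we obtain
\begin{equation}\label{EqIneq}
\gamma(\chi\circ\alpha)\geq\gamma(\chi)
\end{equation}
for every character $\chi$ of $\Pi_2$.

Denote by $\Lambda\subseteq\mr{Div}^0(S)$ the subgroup of divisors that are principal on both $X_1$ and $X_2$. It has finite index, and we fix $e>0$ with $e\cdot\mr{Div}^0(S)\subseteq\Lambda$. For $D\in\Lambda$, let $f_{i,D}$ be a unit on $U_i$ with divisor $D$. If $M$ is prime to $p$, then $\kappa_M(f_{2,D})\circ\alpha$ and $\kappa_M(f_{1,D})$ agree on all inertia subgroups. Therefore, there is a homomorphism
\begin{equation}\label{EqDelta}
\delta_M:\Lambda\longrightarrow J_2[M]\quad\text{with}\quad \delta_M(D)\circ\alpha=\big(\kappa_M(f_{2,D})\circ\alpha\big)\cdot\kappa_M(f_{1,D})^{-1}.
\end{equation}

In the rest of this section, we assume that $g\geq 2$ and $n\geq 4$. For an unramified character $\eta_2$ of $\Pi_2$, we write $\eta_1:=\eta_2\circ\alpha$. The following count of torsion points is of the kind used in \cite{Ray1} and \cite{Tam3}.

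\begin{lemma}\label{LemGeneral}
Let $J'_i\subseteq J_i$ $(i=1,2)$ be dense open subsets. Then, there exists an unramified character $\eta_2$ such that $\eta_i^{p^j}\in J'_i$ for $i=1,2$ and all $j\geq 0$.
\end{lemma}

\begin{proof}
Fix a symmetric very ample line bundle $\mcL$ on $J_i$, and let $M:=p^\nu-1$. The finite set $J_i[M]$ is cut out by sections of $\mcL^{\otimes M^2}$. By B\'ezout's theorem, at most $cM^{2g-2}$ of its points lie outside $J'_i$, where $c$ does not depend on $\nu$. The orbits of the $p$-th power map on $J_i[M]$ have at most $\nu$ elements. So at most $2c\nu M^{2g-2}$ of the $M^{2g}$ elements of $J_2[M]\cong J_1[M]$ fail the condition, and it suffices to take $\nu$ large.
\end{proof}

\subsection{Orbits avoiding a closed subset}\label{SSOrbit}

We have no information on the homomorphisms $\delta_M$, and the next lemma makes such information unnecessary. Its proof uses a stabilizer argument in the style of \cite{LaPi} and \cite{HrWa}. A {\bf cube of side $R$} in $\mbZ^\rho$ means a translate of $\{0,\dots,R-1\}^\rho$.

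\begin{lemma}\label{LemOrbit}
Let $A$ be an abelian variety over $k$, written additively, and $Z\subseteq A$ a closed subset with $0\notin Z$. Let $\rho\geq 1$ and $\epsilon>0$. Then, the following holds for all sufficiently large $\nu$: for every homomorphism $\varphi:\mbZ^\rho\rightarrow A[p^\nu-1]$ and every cube $I\subseteq\mbZ^\rho$ of side at least $p^{\epsilon\nu}$, there exists $a\in I$ such that $p^j\varphi(a)\notin Z$ for all $j\geq 0$.
\end{lemma}

\begin{proof}
Suppose that there are counterexamples for infinitely many $\nu$, and take their ultraproduct with respect to a nonprincipal ultrafilter. We obtain an algebraically closed field ${}^*k$, an infinite $\nu\in{}^*\mbZ$, an internal homomorphism $\varphi:{}^*\mbZ^\rho\rightarrow A({}^*k)$, and an internal cube $I$ of side $R\geq p^{\epsilon\nu}$, for which the conclusion fails. We call a nonnegative hyperreal number {\it moderate} if it is at most $\nu^c$ for some standard $c$, and {\it negligible} if it is at most $\nu^{-c}$ for every standard $c$.

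Let $G$ be minimal among the reduced closed subgroups of $A_{{}^*k}$ that contain $\varphi(L\cdot{}^*\mbZ^\rho)$ for some moderate $L\in{}^*\mbZ_{>0}$, and fix such an $L$. The number $R':=\lfloor R/L\rfloor$ is not moderate, and $I$ contains $L\cdot I'$ for some cube $I'$ of side $R'$.

Fix $j\in{}^*\mbZ$ with $0\leq j<\nu$, and set $\psi(a):=p^j\varphi(La)\in G$. Multiplication by $p^j$ is bijective on every internal subgroup of the image of $\varphi$. Hence, no proper reduced closed subgroup of $G$ contains $\psi(L'\cdot{}^*\mbZ^\rho)$ with $L'>0$ moderate. For a closed subset $W\subseteq G$ and a cube $I_0$, we set
\[
\mu_{I_0}(W):=\sharp\{a\in I_0\mid\psi(a)\in W\}/(R')^\rho.
\]

We claim that $\mu_{I_0}(W)$ is negligible for every closed $W\subsetneq G$ and every cube $I_0$ of side $R'$. Otherwise, choose a counterexample $(W,I_0)$ with $W$ irreducible and of minimal dimension, say $\mu_{I_0}(W)\geq\nu^{-c}$ for a standard positive integer $c$. Set $T:=2^{\rho+1}\nu^c<R'$. Let $I_0^+$ be the cube of side $2R'$ with the same lowest vertex as $I_0$. It is a union of $2^\rho$ cubes of side $R'$. For a standard basis vector $v$ of $\mbZ^\rho$, consider the translates
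\[
W_t:=W+t\psi(v)\qquad(0\leq t<T).
\]
Each satisfies $\mu_{I_0^+}(W_t)\geq\nu^{-c}$. If they were pairwise distinct, then their pairwise intersections would have smaller dimension than $W$, so $\mu_{I_0^+}(W_t\cap W_{t'})<T^{-2}$ for $t\neq t'$. Inclusion-exclusion would give $2^\rho\geq T\nu^{-c}-1=2^{\rho+1}-1$, which is false.

Hence, $L_v\psi(v)$ stabilizes $W$ for some $0<L_v<T$. The reduced stabilizer of $W$ in $G$ is a closed subgroup, and its set of points is internal. It therefore contains $\psi(L'\cdot{}^*\mbZ^\rho)$ for the moderate number $L':=\prod_vL_v$. So the stabilizer is $G$, and $W=G$. This contradiction proves the claim.

Since $0\notin Z$, the claim applies to $Z\cap G$. Thus, for each $j$ with $0\leq j<\nu$, the proportion of $a\in I'$ with $p^j\varphi(La)\in Z$ is less than $1/\nu$. Summing over $j$, we find $a\in I'$ such that $p^j\varphi(La)\notin Z$ for all these $j$. As $p^\nu\varphi=\varphi$ and $La\in I$, this contradicts the choice of the counterexamples.
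\end{proof}

\subsection{Transfer of nondegeneracy}

Words $w_1$ on $U_1$ and $w_2$ on $U_2$ are said to {\bf correspond} if their sequences of divisors coincide. It is essential below that the generality required of $\eta_1$ and $\eta_2$ does not depend on the words.

\begin{prop}\label{PropTransfer}
Suppose that $\eta_1$ and $\eta_2$ are general. Then, for all corresponding words $w_1$ and $w_2$, if $w_2$ is nondegenerate at $\eta_2$, then $w_1$ is nondegenerate at $\eta_1$.
\end{prop}

\begin{proof}
Let $J_2^\circ$ be the intersection of the open sets $J_u$ of Lemma \ref{LemBlock}, for the units $u=f_{2,e(c-b)}$ with $b\neq c$ in $S$. We assume that $\eta_1$, $\eta_2$ are ordinary and that $\eta_2^{p^j}\in J_2^\circ$ for all $j$.

Set $B:=B(w_1)=B(w_2)$, and let $e'$ be the prime-to-$p$ part of $e$. We replace each $w_i$ by its $e'$-fold repetition, which affects neither $B$ nor nondegeneracy. Choose $N$ such that Lemma \ref{LemWindow} applies on both curves and $p^N\equiv 1 \pmod{e'}$. That lemma provides an integer $L$ and units $F_1$, $F_2$ with a common divisor $D_0$. Because of the repetition, we have $D_0\in e'\Lambda$.

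Let $J_2^w$ be the open set of $\theta\in J_2$ for which $C^L_{F_2}:H(\theta^{p^L},B)\rightarrow H(\theta,B)$ is bijective. It contains $\eta_2$ by assumption. Hence, the closed subset
\[
Z:=\eta_2^{-1}\cdot(J_2\setminus J_2^w)\ \cup\ \bigcup_{j\geq 0}\eta_2^{-p^j}\cdot(J_2\setminus J_2^\circ),
\]
in which the union is finite, does not contain the identity of $J_2$.

Let $D_1,\dots,D_\rho$ be the divisors $e(c-b)$ with $b\in B$ and $c\in S\setminus B$. Since $\emptyset\neq B\neq S$, they generate $e\cdot\mr{Div}^0(S)$. Let $m$ be a large multiple of $N$, and set $\nu:=L+\rho m$ and $P:=p^\nu$. For $a=(a_1,\dots,a_\rho)$ in the cube $I$ defined by $0\leq ea_r<p^m$ ($1\leq r\leq\rho$), we set
\[
D(a):=D_0+\sum_{r=1}^\rho a_r\,p^{L+(r-1)m}D_r\ \in\Lambda.
\]
The coefficients of $D(a)$ are positive on $S\setminus B$ and greater than $1-P$ on $B$. Thus, Lemma \ref{LemKummer} applies to $f_{i,D(a)}$. By \eqref{EqCompose}, we have, up to a nonzero scalar,
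\begin{equation}\label{EqFactor}
C^\nu_{f_{i,D(a)}}=C^m_{f_{i,D_\rho}^{a_\rho}}\circ\cdots\circ C^m_{f_{i,D_1}^{a_1}}\circ C^L_{F_i}.
\end{equation}
Each factor maps a space of the form $H(-,B)$ to another such space.

Define a homomorphism $\varphi:\mbZ^\rho\rightarrow J_2[P-1]$ by
\[
\varphi(a):=\delta_{P-1}\Big(\sum_{r=1}^\rho a_r\,p^{L+(r-1)m}D_r\Big).
\]
Since $p$ is invertible modulo $P-1$, its image is $\delta_{P-1}(e\cdot\mr{Div}^0(S))$, which contains $\delta_{P-1}(e\Lambda)=\delta_{P-1}(e'\Lambda)$. Hence, $\delta_{P-1}(D_0)=\varphi(a^0)$ for some $a^0\in\mbZ^\rho$, and $\delta_{P-1}(D(a))=\varphi(a^0+a)$.

The data $Z$, $L$, $\rho$ do not depend on $m$, and the side of $I$ is at least $p^{\nu/(2\rho)}$ for large $m$. We apply Lemma \ref{LemOrbit} to the cube $a^0+I$. It gives $m$ and $a\in I$ such that $\delta_{P-1}(D(a))^{p^j}\notin Z$ for all $j\geq 0$. Set
\[
\theta:=\eta_2\cdot\delta_{P-1}(D(a)).
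\]
Then, $\theta^P=\theta$ and $\theta^{p^j}\in J_2^\circ$ for all $j$. Moreover, $\theta^{p^{\nu-L}}\in J_2^w$, because $N$ divides $\nu-L$.

Consider \eqref{EqFactor} for $i=2$ on $H(\theta,B)$. Its rightmost factor is bijective since $\theta^{p^{\nu-L}}\in J_2^w$. The other factors are bijective by Lemmas \ref{LemBlock} and \ref{LemNeutral}. So Lemma \ref{LemKummer} shows that the character $\chi:=\theta\cdot\kappa_{P-1}(f_{2,D(a)})^{-1}$ satisfies $\gamma(\chi)=g-1+\sharp(B)$.

On the other hand, \eqref{EqDelta} gives
\[
\chi\circ\alpha=\eta_1\cdot\kappa_{P-1}(f_{1,D(a)})^{-1}.
\]
By \eqref{EqIneq} and Lemma \ref{LemKummer}, the composite \eqref{EqFactor} for $i=1$ is bijective on $H(\eta_1,B)$. In particular, $C^L_{F_1}$ is injective on $H(\eta_1,B)$. By Lemma \ref{LemWindow}, (ii), $w_1$ is nondegenerate at $\eta_1$.
\end{proof}

\vspace{6mm}
\section{Reconstructing the curve}

In this final section, we show that $\alpha$ preserves additive relations among units, and we deduce the results stated in the introduction.

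\subsection{Function fields generated by units}

Let $U$ be an affine curve over $k$. We call a subset $\Sigma\subseteq S$ {\bf generating} if, for every $m>0$ prime to $p$, the field $K$ is generated over $k$ by the $m$-th powers of the units with divisor supported on $\Sigma$. For arbitrary $m>0$, the field $K$ is then purely inseparable over the field generated by these powers.

\begin{lemma}\label{LemGenerate}
Suppose that $g\geq 2$, and let $y$, $y'$ be distinct cusps. Then, for every sufficiently large prime $\ell$, there exists a connected cyclic \'etale covering of $X$ of degree $\ell$ on which the preimage of $\{y,y'\}$ is generating.
\end{lemma}

\begin{proof}
Choose a unit $u$ that is not a $p$-th power and whose divisor is a multiple of $y-y'$. Let $\mcF$ be the set of proper subfields of $K$ that either contain $k(u)$ or are fixed fields of subgroups of $\mr{Aut}_k(K)$. This set is finite, and its members have genus less than $g$. Take a prime $\ell\neq p$ exceeding $\sharp(\mcF)$ and all the degrees $[K:F']$ with $F'\in\mcF$. Each $F'\in\mcF$ has at most $\ell^{2g-2}$ unramified $\mbZ/\ell\mbZ$-torsors, whereas $K$ has $\ell^{2g}$. Hence, there is an unramified cyclic extension $K'/K$ of degree $\ell$ that does not come from an unramified cyclic extension of any $F'\in\mcF$.

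Let $m$ be prime to $p$, and let $F\subseteq K'$ be the field generated over $k$ by the $m$-th powers of the units supported above $\{y,y'\}$. It is stable under $\mr{Gal}(K'/K)$. It contains a function with exactly one pole, so it is not contained in $K$. Thus, $F$ is cyclic of degree $\ell$ over $F_0:=F\cap K$, and $K'=KF$. It suffices to show that $F_0=K$.

Suppose that $F_0\neq K$. Since $u^m\in F_0$, either $F_0(u)\neq K$ or $K/F_0$ is Galois. In both cases, $F_0$ is contained in some $F'\in\mcF$. The extension $F'F/F'$ is cyclic of degree $\ell$ and induces $K'/K$. It is unramified, since all ramification indices of $K'/F'$ are at most $[K:F']<\ell$. This contradicts the choice of $K'$.
\end{proof}

\begin{lemma}\label{LemNonzero}
In the situation of Section \ref{SSWord}, let $\Sigma\subseteq S\setminus\{b,c,d\}$ be a generating set containing $x$. Let $h\in K^\times$ be regular away from $x$, and let $m=p^am'$ with $m'>0$ prime to $p$. Then, there exists a unit $\phi$, supported on $\Sigma$ and regular away from $x$, such that
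\[
\Res_x(\phi^mh^{p^a}\omega_{bc})\neq 0
\]
for a general $\eta$.
\end{lemma}

\begin{proof}
We first fix one ordinary $\eta$ for which \eqref{EqKernel} holds, and suppose that the residue vanishes for all such $\phi$. Applying $C^a$, we obtain $\Res_x(\phi^{m'}\xi)=0$, where $\xi:=h\cdot C^a(\omega_{bc})$. Since $\eta$ is ordinary, $\xi$ is nonzero and transforms by a nontrivial character.

The $k$-span of the functions $\phi^{m'}$ is a subring of $\mcO(X\setminus\{x\})$, over which the latter ring is finite. Every unit supported on $\Sigma$ is a quotient of two of the $\phi$, so this subring has fraction field $K$. Hence, it contains a nonzero ideal $H^0(X\setminus\{x\},\mcO_X(-E))$ of $\mcO(X\setminus\{x\})$. By Serre duality, the annihilator of this ideal under the residue pairing on formal Laurent differentials at $x$ is $H^0(X\setminus\{x\},\Omega_X(E))$. Thus, the expansion of $\xi$ at the chosen point above $x$ agrees with that of a rational differential on $X$. It follows that $\xi$ is pulled back from $X$, which is a contradiction.

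So some $\phi$ works for this $\eta$. Set $h':=\phi^mh^{p^a}$, and choose $j$ such that $p^j$ exceeds $e$ and the pole order of $h'$. For $\theta\in J(k)$, consider the map
\[
H(\theta^{p^j},b+c)\longrightarrow H(\theta,c)\oplus\theta|_x
\]
sending $\omega$ to the pair formed by $C^j(u_{bc}\omega)$ and the polar part of $C^j(h'\omega)$ at $x$. Its injectivity is an open condition on $\theta$. Suppose that $\theta$ is an unramified character such that $\theta^{p^j}$ is ordinary and satisfies \eqref{EqKernel}. By \eqref{EqT}, the kernel of the first component is then spanned by $\omega_{bc}$, so injectivity means $\Res_x(h'\omega_{bc})\neq 0$. We have shown that this open condition is nonempty, which completes the proof.
\end{proof}

\subsection{Additive relations among units}

We return to the situation of Section \ref{SSInertia}, with $(g,n)$ arbitrary. Denote by $K_1'\subseteq\widetilde{K}_1$ the fixed field of $\mr{Ker}(\alpha)$, and set $K_2':=\widetilde{K}_2$. Then, $\Pi_2=\mr{Gal}(K_i'/K_i)$ for $i=1,2$.

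Fix an element of $\widetilde{S}_1$ and its image in $\widetilde{S}_2$, and denote both by $\widetilde{b}$. For corresponding coverings $V_1$, $V_2$, consider the group of cuspidal divisors that are principal on both curves and whose support does not contain the cusp below $\widetilde{b}$. Let $\widetilde{\Lambda}$ be the direct limit of these groups under pull-back. For $D\in\widetilde{\Lambda}$, we normalize $f_{i,D}\in K_i'$ to take the value $1$ at $\widetilde{b}$. Then, $D\mapsto f_{i,D}$ is a group homomorphism.

\begin{prop}\label{PropRelation}
Let $D_1,\dots,D_r$ be elements of $\widetilde{\Lambda}$, not necessarily distinct. If $\sum_jf_{1,D_j}=0$, then $\sum_jf_{2,D_j}=0$.
\end{prop}

\begin{proof}
After passing to corresponding coverings, we may assume that the $D_j$ are defined on $U_1$ and $U_2$, and that $g\geq 2$ and $n\geq 4$. Apply Lemma \ref{LemGenerate} to $U_2$ and two cusps not lying below $\widetilde{b}$, with $\ell\geq 3$, and pass to the resulting corresponding coverings. Let $b$ be the cusp below $\widetilde{b}$, and let $c$, $d$ be two other cusps in the same fiber of this cyclic covering. Then, the $f_{i,D_j}$ take the value $1$ at $b$, $c$, and $d$. Moreover, there is a set $\Sigma\subseteq S\setminus\{b,c,d\}$ that is generating on $U_2$. Fix $x\in\Sigma$.

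Let $\Lambda^*$ be the group of $D\in\Lambda$ supported away from $\{b,c,d\}$ such that $f_{1,D}(c)=f_{2,D}(c)=1$. Since $k^\times$ is a torsion group, $\Lambda^*$ has finite index in $\mr{Div}^0(S\setminus\{b,c,d\})$. Adding one suitable element of $\Lambda^*$ to all the $D_j$, we may assume that they are effective away from $x$. Then, all the units $f_{i,D_j}$ are adapted.

Set $h_i:=\sum_jf_{i,D_j}$, and suppose that $h_1=0$ and $h_2\neq 0$. Choose $m=p^am'>0$, with $m'$ prime to $p$, such that $m\cdot\mr{Div}^0(\Sigma)\subseteq\Lambda^*$. Let $\phi$ be the unit on $U_2$ given by Lemma \ref{LemNonzero} for $h_2$, and set
\[
D':=m\dv(\phi),\qquad D'_j:=D'+p^aD_j.
\]
The units $f_{i,D_j'}$ are adapted, and their sum is $h_i':=f_{i,D'}h_i^{p^a}$. Thus, $h_1'=0$, while $\Res_x(h_2'\omega_{bc})\neq 0$ for a general $\eta_2$.

By Lemma \ref{LemGeneral}, we can choose $\eta_2$ such that this residue is nonzero, Proposition \ref{PropWord} applies on both curves, and Proposition \ref{PropTransfer} applies. Next, choose $t$ sufficiently divisible for both $\eta_1$ and $\eta_2$. The words
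\[
w_i:=w_t(f_{i,D_1'},\dots,f_{i,D_r'})\qquad(i=1,2),
\]
formed with the same integer $e$, correspond to each other. By Proposition \ref{PropWord}, $w_2$ is nondegenerate at $\eta_2$ and $w_1$ is degenerate at $\eta_1$. This contradicts Proposition \ref{PropTransfer}.
\end{proof}

\subsection{Proofs of the main theorems}

An isomorphism of schemes $U_1\cong U_2$ amounts to an isomorphism of fields $K_1\xrightarrow{\sim}K_2$ carrying $S_1$ to $S_2$. Its extensions to isomorphisms $\widetilde{K}_1\xrightarrow{\sim}\widetilde{K}_2$ form a single $\Pi_2$-orbit. Hence, Theorem \ref{ThA} follows from the next assertion.

\begin{thm}[cf.~Theorem \ref{ThA}]\label{ThMain}
There exists a unique isomorphism of fields $\iota:\widetilde{K}_1\xrightarrow{\sim}\widetilde{K}_2$ such that $\alpha(\sigma)=\iota\circ\sigma\circ\iota^{-1}$ for all $\sigma\in\Pi_1$. It carries $K_1$ to $K_2$ and $S_1$ to $S_2$. In particular, $\alpha$ is an isomorphism.
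\end{thm}

\begin{proof}
Let $R_i\subseteq K_i'$ be the $\mbF_p$-span of the $f_{i,D}$ with $D\in\widetilde{\Lambda}$. It is a domain of transcendence degree $1$ over $\mbF_p$, and we denote its fraction field by $E_i$. By Proposition \ref{PropRelation}, the assignment $f_{1,D}\mapsto f_{2,D}$ defines a surjective ring homomorphism $R_1\rightarrow R_2$. The quotient of $R_1$ by a nonzero prime ideal is algebraic over $\mbF_p$, so this homomorphism is injective. We thus obtain an isomorphism $E_1\xrightarrow{\sim}E_2$.

Its restriction $E_1\cap k\xrightarrow{\sim}E_2\cap k$ extends to an automorphism of $k$. Since $kE_i=k\otimes_{E_i\cap k}E_i$, we obtain an isomorphism $kE_1\xrightarrow{\sim}kE_2$. Next, apply Lemma \ref{LemGenerate} on arbitrarily large corresponding coverings, with two cusps not lying below $\widetilde{b}$. The cyclic coverings it provides lie in $K_i'$, since $\alpha$ induces a bijection on characters at every level. It follows that $K_i'$ is purely inseparable over $kE_i$. Passing to perfect closures, we obtain an isomorphism
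\[
\iota:(K_1')^{\mr{perf}}\xrightarrow{\sim}(K_2')^{\mr{perf}}.
\]

Let us show that $\iota$ is $\Pi_2$-equivariant. For $\sigma\in\Pi_2$, the automorphism $\tau:=\iota^{-1}\sigma^{-1}\iota\sigma$ is $k$-linear. Let $D\in\widetilde{\Lambda}$ be such that $\sigma D$ also lies in $\widetilde{\Lambda}$. Then, $\sigma f_{i,D}$ is a constant multiple of $f_{i,\sigma D}$ for $i=1,2$, so $\tau(f_{1,D})\in k^\times f_{1,D}$. By Lemma \ref{LemGenerate}, $K_1'$ is the union of the function fields of coverings $V$ having a generating set $\Sigma$ that avoids the cusps below $\widetilde{b}$ and $\sigma^{-1}\widetilde{b}$. The group $\mr{Div}^0(\Sigma)$ is finitely generated, and $k^\times$ is a torsion group. So there is $m>0$ such that $\tau$ fixes the $m$-th power of every unit supported on $\Sigma$. Hence, $\tau$ fixes the function field of $V$, and $\tau=\mr{id}$.

Taking invariants, we have $\iota(K_1^{\mr{perf}})=K_2^{\mr{perf}}$. A function field over $k$ with the same perfect closure as $K_2$ equals $K_2^{p^j}$ for some $j\in\mbZ$. After composing $\iota$ with a power of Frobenius, which preserves equivariance, we may assume that $\iota(K_1)=K_2$. Then, $\iota(K_1')=K_2'$, since $K_i'$ is the separable closure of $K_i$ in $(K_i')^{\mr{perf}}$. By Theorem \ref{ThInertia}, $S_i$ is exactly the set of places of $K_i$ ramified in $K_i'$. So $\iota$ carries $S_1$ to $S_2$. Since $K_2'=\widetilde{K}_2$, it follows that $K_1'=\widetilde{K}_1$. This proves the existence assertion.

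For uniqueness, let $\tau$ be an automorphism of $\widetilde{K}_1$ commuting with $\Pi_1$. It preserves the function field of every covering, and it permutes the ramified places. It preserves each inertia subgroup, so it fixes each element of $\widetilde{S}_1$. Hence, $\tau$ multiplies every unit on every covering by a constant. Any $\zeta\in k^\times$ has the form $\sigma(z)/z$, with $\sigma\in\Pi_1$ and $z$ a root of a nonconstant unit of $U_1$ of order prime to $p$. Since $\tau$ commutes with $\sigma$, this gives $\tau(\zeta)=\zeta$. Thus, $\tau$ is $k$-linear, and Lemma \ref{LemGenerate} shows as above that $\tau=\mr{id}$.
\end{proof}

\begin{cor}[cf.~Theorem \ref{ThB}]\label{CorHom}
Suppose that $n\geq 1$, and let $q_1,q_2\in M_{g,n}$ with $q_1$ closed. Then, the conditions {\rm (a)}, {\rm (b)}, and {\rm (c)} in Theorem \ref{ThB} are equivalent.
\end{cor}

\begin{proof}
Clearly, (c) implies (b). Suppose that (b) holds. Since $\pi_1^{\mr{t}}(q_1)$ is topologically finitely generated, its surjections onto each finite quotient of $\pi_1^{\mr{t}}(q_2)$ form a nonempty finite set. Passing to the inverse limit gives a surjection onto $\pi_1^{\mr{t}}(q_2)$, so (a) holds.

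Suppose that (a) holds, and let $q$ be a closed point of $\overline{\{q_2\}}$. Composing with specialization, we obtain an open homomorphism $\pi_1^{\mr{t}}(q_1)\rightarrow\pi_1^{\mr{t}}(q)$. By Theorem \ref{ThMain}, the curves over $k$ associated to $q_1$ and $q$ are isomorphic as schemes, so $q=q_1$. Closed points are dense in $\overline{\{q_2\}}$, and therefore $q_2=q_1$.
\end{proof}

\begin{cor}[cf.~Theorem \ref{ThC}]\label{CorFinite}
Suppose that $n\geq 1$, and let $q\in M_{g,n}$ be closed. Then, there exists a finite set $\mathcal{G}$ of finite groups such that
\[
\{q'\in M_{g,n}\mid\mathcal{G}\cap\pi_A^{\mr{t}}(q')=\emptyset\}=\{q\}.
\]
\end{cor}

\begin{proof}
For each $q'\neq q$, Corollary \ref{CorHom} gives a group $G_{q'}\in\pi_A^{\mr{t}}(q')\setminus\pi_A^{\mr{t}}(q)$. The set of points $q''$ with $G_{q'}\in\pi_A^{\mr{t}}(q'')$ contains an open neighborhood of $q'$ (cf.~\cite[Section 2.2]{HYZ}, following \cite[Proposition 4.2]{Ste}). Finitely many of these neighborhoods cover the noetherian space $M_{g,n}\setminus\{q\}$, and we take $\mathcal{G}$ to be the set of the corresponding groups.
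\end{proof}

\end{document}
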